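\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title{Equidistribution of Unipotent Orbits at Products of Two Primes in Finite-Volume Quotients of Simple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the points $xu(n)$ in $\Gamma\backslash G$, where $G$ is a simple Lie group, $\Gamma$ is an arbitrary lattice, $\{u(t)\}$ is a unipotent one-parameter subgroup and $n$ runs over the products of two primes. We prove that these points are equidistributed whenever the orbit $xu(\R)$ is dense. The same holds for products of $k$ primes for every $k\geq2$. Forni, Kanigowski and Radziwi\l\l\ \cite{FKR} proved this for $k=2$ and $G=\SL(2,\R)$, with $\Gamma$ cocompact arithmetic or equal to $\SL(2,\Z)$. Our proof needs no arithmeticity, no Diophantine condition and no rate of equidistribution.
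\end{abstract}

\section{Introduction}
By the theorems of Dani and Smillie \cite{DS} and Ratner \cite{R2,R3}, a unipotent orbit in a homogeneous space of finite volume is equidistributed in its closure. Much less is known when the orbit is sampled along a set of density zero. Venkatesh \cite{V} treated the times $n^{1+\gamma}$, for small $\gamma$, in compact quotients of $\SL(2,\R)$, and Zheng \cite{Z} did so for Diophantine points in non-compact quotients.

Margulis conjectured that non-periodic horocycle orbits are equidistributed at prime times. This has led to a study of almost primes. On the modular surface, Sarnak and Ubis \cite{SU} showed that limit measures along the primes are absolutely continuous, and that times with at most ten prime factors give a dense set. Streck \cite{St} extended the first statement to all lattices in $\SL(2,\R)$. McAdam \cite{M} proved density at almost primes for abelian horospherical flows in certain quotients of $\SL(n,\R)$. Kanigowski and Radziwi\l\l\ \cite{KR} obtained density at primes on the modular surface under the Hardy--Littlewood conjecture.

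The work closest to ours is that of Forni, Kanigowski and Radziwi\l\l\ \cite{FKR}. They proved equidistribution of non-periodic horocycle orbits at products of two primes, when $\Gamma$ is $\SL(2,\Z)$ or a cocompact arithmetic lattice in $\SL(2,\R)$. They rely on the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang \cite{LMW} for the square of the flow. As far as we know, the problem has remained open for general lattices in $\SL(2,\R)$ and for all larger simple groups. We settle it here.

Throughout, $G$ is a connected non-compact simple Lie group with finite center, $\Gamma$ is a lattice in $G$, and $\mu$ is the invariant probability measure on $X=\Gamma\backslash G$. We fix a nontrivial Ad-unipotent one-parameter subgroup $u(t)=\exp(t\xi)$ and write $u=u(1)$. Let $E_k(N)$ be the set of $n\leq N$ with exactly $k$ prime factors, counted with multiplicity.

\begin{theorem}[Main theorem]\label{main}
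Suppose that $xu(\R)$ is dense in $X$, and let $k\geq2$. Then for every bounded continuous function $f$ on $X$,
$$\frac1{|E_k(N)|}\sum_{n\in E_k(N)}f(xu(n))\to\int_Xf\,d\mu.$$
\end{theorem}

With \cite{DS}, this gives the following.

\begin{corollary}
Let $\Gamma$ be any lattice in $\SL(2,\R)$. Every non-periodic horocycle orbit in $\Gamma\backslash\SL(2,\R)$ is equidistributed, and in particular dense, at the products of two primes.
\end{corollary}

The main theorem will follow from a bilinear estimate. To state it we need some notation. We write $\E_{t\leq Y}=\frac1Y\sum_{1\leq t\leq Y}$. The symbol $p\sim M$ means that $p$ is a \emph{prime} in $(M,2M]$, and $\E_{p\sim M}$ is the average over such primes. Let $W_z$ be the product of the primes up to $z$, and let
$$\nu_z(n)=\frac{W_z}{\phi(W_z)}1_{(n,W_z)=1}.$$
This function has mean one and is $O(\log z)$.

\begin{theorem}\label{bilinear}
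Suppose that $xu(\R)$ is dense. Let $f:X\to[-1,1]$ be of class $C^1$ and constant outside a compact set, with $\int f\,d\mu=0$. Let $0<\epsilon<1/4$ and $w=(\log Z)^{1/2}$. Then
$$\E_{n\leq Z}\,\nu_w(n)\left|\E_{p\sim M}\,a_pf(xu(pn))\right|^2\to0\qquad(Z\to\infty),$$
uniformly for $a_p\in[-1,1]$ and
\begin{equation}\label{range}
\exp((\log Z)^\epsilon)\leq M\leq\exp((\log Z)^{1-\epsilon}).
\end{equation}
\end{theorem}

One step of our proof resembles the scheme of Zheng \cite{Z}, which builds on \cite{V}. There one cuts a sparse set of times into arithmetic progressions, compares the average over each progression with an unrestricted average, and shows that the base points where the comparison fails are rare. In \cite{Z} the comparison comes from effective equidistribution, and the bad base points are controlled by a Diophantine condition. We control the bad base points by counting instead: up to a small error, there are only polynomially many orbit segments of a given length.

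The strategy is then as follows. If Theorem \ref{bilinear} fails, the comparison produces a single function $B$ on $\Z$ which correlates with orbit segments along typical progressions of gap $m$, for many $m\sim M$. Ratner's measure classification forces $B$ to correlate with a function that varies slowly on residue classes of bounded modulus. This is a statement about the flow in continuous time, and it contradicts a theorem of Dani and Margulis.

Several ingredients have earlier sources. The use of joinings for bilinear sums is due to Bourgain, Sarnak and Ziegler \cite{BSZ}. Multiplying by a prime and then discarding the divisibility condition is Tao's idea \cite{T1}; Proposition \ref{ap} takes the place of his entropy decrement argument. Lemma \ref{chowla} combines the moment proof that Chowla's conjecture implies Sarnak's with the method of \cite{FHK}, in the spirit of \cite{T2,FH}. Lemma \ref{join} is a standard consequence of Ratner's theory (compare \cite{R1}).

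Section 2 collects the theorems that we quote. Section 3 contains the estimates along progressions, and section 4 shows how to remove the weight $\nu_w$. In section 5 we study self-joinings. We prove Theorem \ref{bilinear} in section 6 and the main theorem in section 7. Section 8 discusses the limits of the method.

\section{Prerequisites}
Until the end of section 6 we fix $x,f,\epsilon$ as in Theorem \ref{bilinear}, and put $F(n)=f(xu^n)$ and $\nu=\nu_w$. Implied constants may depend on these data. We work with a sequence of parameters $Z\to\infty$, $M$ satisfying (\ref{range}), and $Y\in[Z,Z^2]$. The symbol $o(1)$ refers to this sequence, and we pass to subsequences freely. The letters $p,m,\ell$ denote primes. We set
$$T=\lceil(\log M)(\log\log Z)^3\rceil.$$

In the next two theorems, $\Gamma'$ is a lattice in a connected Lie group $G'$, and $v(t)$, $v_i(t)$ are Ad-unipotent one-parameter subgroups.

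\begin{theorem}[Ratner \cite{R2,R3}]\label{ratner}
Every ergodic $v(1)$-invariant probability measure on $\Gamma'\backslash G'$ is carried by one closed orbit of its stabilizer. For every $g\in G'$ there is a closed connected subgroup $L\supset gv(\R)g^{-1}$ such that $\Gamma'L$ is closed of finite volume and $\Gamma'gv(t)$ is equidistributed in $\Gamma'Lg$. As $g$ and $v$ vary, only countably many groups $L$ occur.
\end{theorem}

\begin{theorem}[Dani and Margulis {\cite[Theorem 2]{DM}}]\label{dm}
Suppose that $v_i\to v$, that $T_i\to\infty$, and that $zv(t)$ is equidistributed in $\Gamma'\backslash G'$. Then the segments $zv_i([0,T_i])$ become equidistributed in $\Gamma'\backslash G'$.
\end{theorem}

We write $\|\cdot\|_{U^s(I)}$ for the normalized Gowers norm on an interval $I$, and $\|\alpha\|$ for the distance from $\alpha\in\R$ to $\Z$.

\begin{theorem}\label{primes}
Let $s\geq2$.
\begin{enumerate}
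\item Let $L_0,\dots,L_n$, with $1\leq n\leq s$, be fixed pairwise non-proportional integer linear forms on $\Z^2$. Let $g_i$ be supported on an interval $I_i$ of length $\asymp M$, with $|g_i|\leq1$ for $i\geq1$. Then $|\sum_{v\in\Z^2}\prod_ig_i(L_iv)|\ll M^2\|g_0\|_{U^s(I_0)}$.
\item Let $\Lambda'(n)=\log n$ for prime $n$, and $\Lambda'(n)=0$ otherwise. Then
$$\lim_{z\to\infty}\limsup_{N\to\infty}\max_{\substack{1\leq b\leq W_z\\(b,W_z)=1}}\Big\|\frac{\phi(W_z)}{W_z}\Lambda'(W_z\cdot+b)-1\Big\|_{U^s[1,N]}=0.$$
\item Given $\beta,\tau>0$, there are $q\in\mathbb N$ and $C_1>0$ with the following property for large $M$. If $\|q\alpha\|>C_1/M$, then in any subinterval of $(M,2M]$ of length $\tau M$, the proportion of primes $m$ with $\|\alpha m\|<\beta$ is at most $3\beta$.
\end{enumerate}
\end{theorem}

Part 1 is the generalized von Neumann inequality. Part 2 is \cite[Theorem 7.2]{GT}, completed by \cite{GT2,GTZ}. Part 3 follows from the Erd\H os--Tur\'an inequality, Vinogradov's estimate and the Siegel--Walfisz theorem (see \cite{IK}).

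\begin{lemma}\label{cells}
There is an integer $D$ such that, for each integer $S\geq2$, the space $X$ has a partition into at most $S^D$ cells with $|f(yu^j)-f(y'u^j)|\leq1/S$ whenever $y,y'$ lie in one cell and $0\leq j\leq S$.
\end{lemma}
\begin{proof}
Let $f$ be constant outside the compact set $C$. We have $\|\operatorname{Ad}u^j\|\ll S^{\dim G}$ for $|j|\leq S$. Partition $C$ into $S^{O(1)}$ pieces of diameter at most $cS^{-\dim G-1}$, with $c$ small. Sort the points $y$ by the first $j\in[0,S]$ with $yu^j\in C$, if there is one, and by the piece containing $yu^j$.
\end{proof}

For an integer $H\geq2$ we define $F_H$ on each interval $[iH,(i+1)H)$ by replacing $xu^{iH}$ with a fixed representative of its cell. Then $|F-F_H|\leq1/H$, and the sequence $F_H$ has $H^{O(1)}$ distinct words of length $H$.

\begin{lemma}\label{generic}
Let $Q\in\mathbb N$, $\tilde X=X\times\R/Q\Z$, $v(s)=(u(s),s)$ and $\tilde x=(x,0)$. Then $\tilde xv(s)$ is equidistributed in $\tilde X$, and $xu^n$ is equidistributed in $X$. For all but countably many $\alpha>0$, the trajectory $(\tilde xv(s),\tilde xv(\alpha s))$ is equidistributed in $\tilde X^2$.
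\end{lemma}
\begin{proof}
The flow on $(X,\mu)$ is mixing by the Howe--Moore theorem, so it is disjoint from the circle rotation. This gives the first claim. Testing it on $g(yu(-\{s\}))$ gives the second. If $\alpha$ is exceptional, Theorem \ref{ratner} attaches to it a group $L$ with a proper closed orbit. Two values of $\alpha$ cannot share $L$, since that orbit would then contain the dense set $\tilde xv(\R)\times\tilde xv(\R)$.
\end{proof}

\section{Averages Along Arithmetic Progressions}
The following proposition plays the role of \cite[Theorem 1.2]{Z} together with the control of base points in \cite[section 4]{Z}.

\begin{proposition}\label{ap}
Let $H\geq2P$ be an integer, and let $\Omega\geq3$, $P\geq\max\{16,(\log\Omega)^{10}\}$ and $N\geq(H\Omega)^{100}$. For $\ell\sim P$ let $g_\ell:\Z\to\R$. Assume that
\begin{enumerate}
\item $\sum_{1\leq h\leq H,\ h\equiv a\ (\ell)}|g_\ell(t+h)|\leq BH/\ell$ for all $t,a,\ell$;
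\item the array $\omega(t)=(g_\ell(t+h))_{\ell\sim P,\,1\leq h\leq H}$ takes at most $\Omega$ values.
\end{enumerate}
Then
$$\sum_{\ell\sim P}\frac1\ell\left|\E_{t\leq N}(\ell1_{\ell|t}-1)g_\ell(t)\right|\ll BP^{-1/4}.$$
\end{proposition}
\begin{proof}
We may take $B=1$ and absorb the signs into $g_\ell$. For a value $\omega$ of the array put
$$\Xi_\omega(t)=\sum_{\ell\sim P}\frac1\ell\,\E_{h\leq H}(\ell1_{\ell|t+h}-1)\omega_{\ell,h}.$$
The quantity to be bounded is $\E_{t\leq N}\Xi_{\omega(t)}(t)+O(H/N)$. For fixed $\omega$, the $\ell$-th term of $\Xi_\omega$ is $\ell$-periodic, has mean zero and is at most $2/\ell$ in size. Let $r=\lceil10\log\Omega/\log P\rceil$. If the residues of $t$ were independent and uniform, the $2r$-th moment of $\Xi_\omega$ would be at most $(Cr/P)^r$. Each term in the expansion of $\Xi_\omega^{2r}$ has period at most $(2P)^{2r}$, and $P^{4r}\leq P^4\Omega^{40}\leq N$. Hence
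$$\E_{t\leq N}\Xi_\omega(t)^{2r}\leq(Cr/P)^r+O((4P)^{2r}/N)\leq(C'r/P)^r.$$
Summing over $\omega$ and using H\"older's inequality, we get
$$\E_{t\leq N}|\Xi_{\omega(t)}(t)|\leq\Omega^{1/2r}(C'r/P)^{1/2}\ll P^{\frac1{20}+\frac1{20}-\frac12}.\qedhere$$
\end{proof}

We give two applications. The first will be used for sieving.

\begin{lemma}\label{typeI}
There is $\theta>0$ with the following property. Let $p,p'\leq Z^\theta$ and $(\log Z)^{10}\leq w_1\leq Z^\theta$, and put $A(d)=\E_{n\leq Z/d}\,\nu(n)F(pdn)F(p'dn)$. Then
$$\sum_{d\leq Z^\theta,\ (d,W_{w_1})=1}\frac{|A(d)-A(1)|}d\ll(\log Z)^3w_1^{-1/4}.$$
\end{lemma}
\begin{proof}
Let $H=\lceil2Z^\theta\rceil$. We may replace $F$ by $F_{H^3}$. For $e\leq Z^\theta$, the sequence $\nu(n)F(pen)F(p'en)$ then has at most $W_wH^{O(1)}$ words of length $H$. For small $\theta$, Proposition \ref{ap} applies to this sequence on dyadic ranges, with $N=Z/e$ and $B\ll\log w$. Since $\nu(\ell n)=\nu(n)$ for $\ell>w$, it gives
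$$\sum_{w_1<\ell\leq Z^\theta}\frac{|A(e\ell)-A(e)|}\ell\ll w_1^{-1/4}\log w.$$
Now use $|A(d)-A(1)|\leq\sum_{e\ell e'=d}|A(e\ell)-A(e)|$ and sum over $e$ and $e'$.
\end{proof}

For the second application put
$$R=\lceil(\log\log Z)^4\rceil,\qquad H=\lceil\exp((\log Z)^{1-\epsilon/2})\rceil,\qquad\bar F=F_H.$$
Given a finite set $A\subset\Z$ and a set $\cP$ of primes $p\sim M$, we define the configuration
$$\operatorname{conf}(t;A,\cP)=\left\{\big(h,p,\bar F((t+h)/p)\big):h\in A,\ p\in\cP,\ p\mid t+h\right\}.$$

\begin{lemma}\label{conf}
Fix $\cP$ and an integer $Q\leq H$. For each $\ell\sim M$ outside $\cP$, let $A_\ell\subset[-M^2,M^2]$ have at most $6T$ elements. Let $\Phi_\ell(t)\in[-1,1]$ be a function of $t\bmod Q$ and $\operatorname{conf}(t;A_\ell,\cP)$. Then
$$\sum_{\ell\sim M,\ \ell\notin\cP}\frac1\ell\left|\E_{t\leq Y}(\ell1_{\ell|t}-1)\Phi_\ell(t)\right|\ll\frac{e^{-R}}{\log M}.$$
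\end{lemma}
\begin{proof}
Let $I_\ell(t)$ be the set of primes which occur in the configuration. For $S\subset I_\ell(t)$, let $\Phi_\ell(t;S)$ be the value of $\Phi_\ell$ when only the primes of $S$ are kept, with value zero where this is undefined. Put
$$\Phi_\ell^S(t)=1_{S\subset I_\ell(t)}\sum_{S'\subset S}(-1)^{|S\setminus S'|}\Phi_\ell(t;S').$$
Then $\Phi_\ell=\sum_{S\subset\cP}\Phi_\ell^S$ and $|\Phi_\ell^S|\leq2^{|S|}$.

Let $|S|\leq10R$. The event $S\subset I_\ell(t)$ has period $\prod_{p\in S}p$, which is prime to $\ell$ and at most $H^{1/2}$. Its density is at most $\delta_S=\prod_{p\in S}6T/p$. Also $\sum_{p\in\cP}6T/p\leq R$.

Discarding the sets with $|S|>10R$ changes $\Phi_\ell(t)$ by $O\big(3^{10R}\binom{|I_\ell(t)|}{10R}\big)$. With either weight $1$ or $\ell1_{\ell|t}$, this has mean $O((3R)^{10R}/(10R)!)=O(e^{-R})$.

For each remaining $S$ we apply Proposition \ref{ap} to $(\Phi_\ell^S)_\ell$, with $B\ll2^{|S|}\delta_S$. The array is determined by $t\bmod Q\prod_{p\in S}p$ and by one word of $\bar F$ of length $H$ for each $p\in S$. Thus $\Omega=H^{O(R)}=Z^{o(1)}$ is allowed. The total over $S$ is $O(e^{2R}M^{-1/4})$, which is acceptable by (\ref{range}).
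\end{proof}

\section{Removing the Sieve Weight}
We lower the level of the weight $\nu$ in steps. For large $z$ put
$$z'=(\log z)^{50},\qquad S=\lceil(\log z)^7\rceil.$$

\begin{lemma}\label{thin}
Let $n\leq S^2$ and $\kappa\in\{1,2\}$. Let $b=(b_{i,a})_{i\leq n,\,a\leq\kappa}$ be a random array of integers. Assume that for every $\ell\in(z',z]$, the probability that two of its entries are congruent modulo $\ell$ is $O(n^2/\ell)$. Let $t$ be uniform modulo $W_z$ and independent of $b$. Let $\mathcal C\subset[-1,1]^n$ depend only on $b$, with $\log(2|\mathcal C|)\ll n/(\log z)^6$. Then
$$\E\max_{c\in\mathcal C}\Big|\E_{i\leq n}\,c_i\Big(\prod_a\nu_z(t+b_{i,a})-\prod_a\nu_{z'}(t+b_{i,a})\Big)\Big|\ll\frac1{\log z}.$$
\end{lemma}
\begin{proof}
Condition on $b$ and $t\bmod W_{z'}$. The sets $\{(i,a):\ell\mid t+b_{i,a}\}$, for $\ell\in(z',z]$, are independent. Compare each with a set that contains every $(i,a)$ independently with probability $1/\ell$. The total variation distance is $O(n^2/\ell^2)$ if the entries are distinct modulo $\ell$, and $O(n/\ell)$ in any case. The expected total distance is therefore $O(n^3/z')=O((\log z)^{-5})$. Our statistic is $O((\log z)^2)$, so we may pass to the independent model. There the $n$ summands are independent, of mean zero and of size $O((\log z)^2)$. Hoeffding's inequality bounds the expected maximum by $O((\log z)^2\sqrt{\log(2|\mathcal C|)/n})$.
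\end{proof}

Fix a large constant $z_*$. Starting from $w$, iterate $z\mapsto z'$ until the value is at most $z_*$, and call the resulting weight $\nu_*$. The sum of $1/\log z$ over the steps is $O(1/\log z_*)$. Along a subsequence, $\nu_*$ is a fixed periodic function. At every step $S\leq T$. In the applications below, shifting $t$ by $O(SM)$ or treating its residues as uniform costs $O(Z^{-1/2})$, and we omit these errors.

Next we introduce the functions to which this will be applied. Since $xu^n$ is equidistributed for the ergodic measure $\mu$ and $T\to\infty$, there are sets $\mathcal G=\mathcal G(Z)\subset X$ with two properties. First, $\E_{j\leq T}\,\delta_{yu^j}\to\mu$ uniformly for $y\in\mathcal G$. Second, $xu^n\in\mathcal G$ for all but a proportion $o(1)$ of $n\leq Y/M$.

\begin{definition}
A function $\varphi(t)=\chi(t)f(y(t))$ on $\Z$ is \emph{$m$-admissible} if each residue class modulo $m$ is a disjoint union of blocks $\{s+m,\dots,s+Tm\}$ such that, on each block, $\chi$ is a constant in $\{-1,0,1\}$ and $y(s+mj)=y_su^j$ for some $y_s\in\mathcal G$.
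\end{definition}

\begin{lemma}\label{grid}
For every $\eta>0$ there is $C_\eta$ with the following property. Let $\varphi_m$ be $m$-admissible for $m\sim M$. Let $g$ be a linear combination of translates of $\E_{m\sim M}\varphi_m$, with real coefficients of total absolute value at most $2$. Then
$$\E_{t\leq Y}\,\nu(t)g(t)^2\leq C_\eta\,\E_{t\leq Y}\,g(t)^2+\eta+o(1).$$
\end{lemma}
\begin{proof}
Translates of admissible functions are admissible. So it is enough to show, at each step and for two admissible families, that
$$\E_{m,m'\sim M}\left|\E_{t\leq Y}(\nu_z-\nu_{z'})(t)\varphi_m(t)\varphi'_{m'}(t)\right|\ll1/\log z.$$
Indeed, we then take $z_*$ large and let $C_\eta$ bound $\nu_*$.

Replace $t$ by $t+mj+m'j'$ and average over $j,j'\leq S$. On each row of this grid $\varphi_m$ meets at most two blocks. By Lemma \ref{cells}, it is within $1/S$ of one of $S^{O(1)}$ fixed sequences. The same holds for $\varphi'_{m'}$ on each column. Hence the product is within $2/S$ of a fixed set $\mathcal C$ with $\log|\mathcal C|\ll S\log S$.

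Given $m$, two grid points can be congruent modulo $\ell\in(z',z]$ only if $m'$ lies in one of $O(S^2)$ classes. By the Brun--Titchmarsh inequality this has probability $O(S^2/\ell)$. Lemma \ref{thin} applies with $n=S^2$ and $\kappa=1$.
\end{proof}

For fixed $q\in\mathbb N$ and $0<\rho<1/q$ we define the local average
$$g^\flat(t)=\frac1{\lfloor\rho M\rfloor}\sum_{1\leq l\leq\rho M}g(t+ql).$$

\begin{proposition}\label{slow}
Fix $q$ and $\rho$. If $|\Theta|\leq1$ and $a_p=O(1)$, then
$$\E_{p\sim M}\,a_p\,\E_{t\leq Y}\,p1_{p|t}\,\nu(t)F(t/p)\Theta^\flat(t)=o(1).$$
\end{proposition}
\begin{proof}
Let $r_p(t)\in[0,p)$ be the residue of $t$. Moving the local average to the other factor gives $\E_{t\leq Y}\Theta(t)\E_{p\sim M}a_p\psi_p(t)+o(1)$, where
$$\psi_p(t)=\frac p{\lfloor\rho M\rfloor}(\nu F)(\lfloor t/p\rfloor)\,1\big[r_p(t)\in\{q,2q,\dots,\lfloor\rho M\rfloor q\}\big].$$
By the Cauchy--Schwarz inequality it suffices to prove
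\begin{equation}\label{psi}
\E_{p,p'\sim M}\left|\E_{t\leq Y}\psi_p(t)\psi_{p'}(t)\right|=o(1).
\end{equation}
The diagonal is negligible, so let $p>p'$.

We first replace $\nu$ by $\nu_*$. At the step from $z$ to $z'$, replace $t$ by $t+pj$ and average over $j\leq S$. Put $r=r_p(t)$, $r'=r_{p'}(t)$ and $n_j=\lfloor(r'+pj)/p'\rfloor$. The $n_j$ are distinct and at most $2S+1$. The weight is
$$\nu_z(t-r+pj)\,\nu_z(t-r'+p'n_j),$$
and $r$, $r'$ and $t\bmod W_z$ are independent. Two shifts of the same kind are never congruent modulo $\ell\in(z',z]$. Since $r$ is uniform, two given shifts of different kinds are congruent with probability $O(1/\ell)$. Given $r$ and $r'$, the remaining factor is, as a sequence in $j$, within $O(1/S)$ of one of $S^{O(1)}$ bounded sequences. Lemma \ref{thin} applies with $n=S$ and $\kappa=2$. Thus we may use $\nu_*$ in (\ref{psi}), at a cost $O(1/\log z_*)$.

Let $Q$ be $q$ times the period of $\nu_*$, and take $\tilde X$ as in Lemma \ref{generic}. On each class of $t$ modulo $q$ we now have $\psi_p(t)=\Psi_p(\tilde xv(t/p))$, where
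$$\Psi_p(y,s)=f(yu(-\{s\}))\,\kappa_p(s)$$
and $\kappa_p$ is a step function on $\R/Q\Z$ of size $O(1)$ with $O(1)$ steps. Note that $\Psi_p$ has integral zero. Up to $o(1)$, the average of $\psi_p\psi_{p'}$ over the class equals the average of $\Psi_p(\tilde xv(s))\Psi_{p'}(\tilde xv(sp/p'))$ over real $s\in[0,Y/p]$. Suppose that $p/p'\to\alpha$, where $\alpha$ is not exceptional in Lemma \ref{generic}. Along a subsequence the step functions converge, and Theorem \ref{dm} shows that this average tends to zero.

If a positive proportion of the pairs $(p,p')$ had correlation bounded away from zero, then by the prime number theorem their ratios would accumulate on a set of positive measure. That set would contain a non-exceptional $\alpha$, which is impossible. Letting $z_*\to\infty$ proves (\ref{psi}).
\end{proof}

\section{Self-Joinings and Admissible Functions}
In this section we show that an average of admissible functions is close to its local average. We write $\|g\|_2^2=\E_{t\leq Y}|g(t)|^2$.

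\begin{lemma}\label{join}
Let $\lambda$ be an ergodic measure for the diagonal action of $u$ on $X^n$, with all marginals equal to $\mu$.
\begin{enumerate}
\item The system has no eigenvalue other than $1$.
\item If one coordinate is independent of each of the others, it is independent of them jointly.
\item If $n=2$ and $\lambda\neq\mu\times\mu$, then $\lambda$ is the homogeneous measure on $\Gamma^2L(e,g)$, where $g\in G$ and $L$ belongs to a fixed countable family. The first projection $\Gamma^2L\to X$ has finite degree $d(L)$, and $gug^{-1}$ depends only on $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{ratner}, $\lambda$ is homogeneous. The Lie algebra $\mathfrak l\subset\mathfrak g^n$ of its stabilizer maps onto each factor. As $\mathfrak g$ is simple, $\mathfrak l$ is a product of twisted diagonal copies of $\mathfrak g$, indexed by a partition of the coordinates. Such an algebra is its own normalizer. It is normalized by the unipotent element $(u,\dots,u)$, so it contains $(\xi,\dots,\xi)$. Hence $\lambda$ lives on one orbit of the connected group. This gives part 2.

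By the Jacobson--Morozov theorem, this group contains elements which conjugate the diagonal flow to all of its positive rescalings. Since $L^2(\lambda)$ is separable, the flow has no nonzero eigenfrequency. This gives part 1.

In part 3, the Lie algebra of $L$ is the graph of an automorphism $\alpha$, and $\operatorname{Ad}(g)\xi=\alpha(\xi)$. The first projection of $L\cap\Gamma^2$ is a lattice contained in $\Gamma$, so the degree is finite. Countability is part of Theorem \ref{ratner}.
\end{proof}

\begin{lemma}\label{ww}
Fix $\beta>0$ and put
$$\Delta_J(z,z')=\max_{J_1\leq J}\ \sup_{\|\alpha\|\geq\beta}\frac1J\Big|\sum_{0\leq j<J_1}f(zu^j)f(z'u^j)e^{2\pi i\alpha j}\Big|.$$
Then $\int\Delta_J\,d\lambda\to0$ as $J\to\infty$, uniformly over all measures $\lambda$ on $X^2$ with marginals $\mu$.
\end{lemma}
\begin{proof}
Suppose not. By the ergodic theorem, there are points $z,z'$, lengths $J_1\asymp J\to\infty$ and frequencies $\alpha_J\to\alpha\neq0$ in $\R/\Z$ such that the normalized sum stays away from zero, while the empirical measures of $z$ and of $z'$ tend to $\mu$. Take a limit of the empirical measures of $(zu^j,z'u^j,j\alpha_J)$, $j<J_1$. Its projection to $X^2$ is a self-joining with eigenvalue $e^{2\pi i\alpha}$. A positive measure set of its ergodic components then has this eigenvalue, contrary to Lemma \ref{join}.
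\end{proof}

Put $d_J(z,z')=\frac1J\sum_{0\leq j<J}|f(zu^j)-f(z'u^j)|^2$, and let $d_\infty$ be the limit when it exists.

\begin{lemma}\label{isolated}
Let $y,z_0,z_1,\dots$ be random points of $X$, each with law $\mu$. Assume that their joint law is invariant under the diagonal action of $u$ and under finite permutations of the $z_i$. Let $\eta>0$. Then almost surely, either $d_\infty(z_0,z_i)<\eta^2$ for some $i\geq1$, or $(y,z_0)$ is generic for $\mu\times\mu$.
\end{lemma}
\begin{proof}
Cover $G$ by countably many compact sets $O$ such that $|f(zg)-f(zg')|\leq\eta/2$ for $z\in X$ and $g,g'\in O$. Fix $O$, and fix $L$ as in Lemma \ref{join}. In an ergodic component of the joint law, call $i$ \emph{special} if $d_\infty(z_i,z_{i'})\geq\eta^2$ for all $i'\neq i$, and the law of $(y,z_i)$ is homogeneous on $\Gamma^2L(e,g_i)$ for some $g_i\in O$.

Given $d(L)+1$ special indices, two of the points $z_ig_i^{-1}$ must coincide, as they lie in the fiber over $y$. All these points evolve by the same element $g_iug_i^{-1}$, so coincidence is an invariant event. Some pair therefore coincides almost surely in the component, and then $d_\infty(z_i,z_{i'})<\eta^2$. Hence there are at most $d(L)$ special indices. By exchangeability, $0$ is special with probability zero. Now take the union over $L$ and $O$.
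\end{proof}

Let $s=2D+2$, with $D$ as in Lemma \ref{cells}, and define
$$U(\psi)=\E_{h\in[1,M]^s}\Big|\E_{t\leq Y}\prod_{\omega\in\{0,1\}^s}\psi(t+\omega\cdot h)\Big|.$$

\begin{lemma}\label{chowla}
For every $\eta>0$ there are constants $S$ and $C$ such that every $\psi:\Z\to[-1,1]$ satisfies
$$\E_{m\sim M}\,\E_{t\leq Y}\sup_{y\in X}\left|\E_{j\leq S}f(yu^j)\psi(t+mj)\right|\leq\eta+CU(\psi)+o(1).$$
\end{lemma}
\begin{proof}
At a cost $1/S$, restrict $y$ to the at most $S^D$ representatives of the cells. Bound the $s$-th power of the maximum by the sum of the $s$-th powers, and expand. There are $O(S^{D+1})$ tuples $(j_1,\dots,j_s)$ in which no value occurs exactly once. They contribute $O(1/S)$ in total, and we fix $S$ large.

For any other tuple put $c(n)=\E_{t\leq Y}\prod_i\psi(t+nj_i)$, where $j_1$, say, occurs only once. It is enough to prove $|\E_{m\sim M}c(m)|\leq\eta'+O_{\eta'}(U(\psi))+o(1)$ for every $\eta'>0$. We have
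$$\E_{m\sim M}c(m)=\frac1M\sum_{M<n\leq2M}\Lambda'(n)c(n)+o(1).$$
Restrict $t+nj_1$ to $(a,a+M]$ and average over $a\leq Y$. Split $t$ and $n$ into classes modulo $W_z$. Parts 1 and 2 of Theorem \ref{primes}, with $L_0=n$, let us replace $\Lambda'$ by $\nu_z$ with error $\eta'/2+o(1)$, for some fixed large $z$. Part 1 with $L_0=t+nj_1$ bounds the result by $O_z(\E_{a\leq Y}\|\psi\|_{U^s(a,a+M]})$. Expanding the norm gives
$$\E_{a\leq Y}\|\psi\|_{U^s(a,a+M]}^{2^s}\ll U(\psi)+o(1).$$
Young's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{rigid}
Let $\varphi_m=\chi_mf(y_m)$ be $m$-admissible for $m\sim M$, and let $\Theta=\E_{m\sim M}\varphi_m$. Along a subsequence the following holds. For every $\eta>0$ there are $q$ and $\rho<1/q$ with $\limsup\|\Theta-\Theta^\flat\|_2\leq\eta$.
\end{proposition}
\begin{proof}
It suffices to get the bound $O(\eta)$. We shall choose a large integer $K$, and then a large integer $J$. Cut $\Z$ into intervals $I=[t_0,t_0+\lfloor JM\rfloor)$ with a uniformly random offset. For each $I$ and $m$ choose $b_1,b_2,\dots$ independently and uniformly in $[0,m)$, and put $z_i=y_m(t_0+b_i)$. A bare $\E$ will denote the expectation over these choices.

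Write $t\in I$ as $t_0+b+mj$, with $0\leq b<m$ and $0\leq j<J$. Since $T\to\infty$, we may assume at a cost $o(1)$ that any bounded number of steps of length $m$ stay in one block. For $1\leq i\leq K$, let $\mathcal B_i$ be the set of $b$ for which $i$ is the least index with $d_J(y_m(t_0+b),z_i)<\eta^2$. Let $\mathcal B_0$ consist of the other $b$. Define
$$\varphi_{m,0}(t)=1_{\mathcal B_0}(b)\varphi_m(t),\qquad\varphi_{m,i}(t)=1_{\mathcal B_i}(b)\chi_m(t_0+b)f(z_iu^j),$$
and $\Theta_i=\E_{m\sim M}\varphi_{m,i}$. By construction,
\begin{equation}\label{split}
\Big\|\Theta-\sum_{i=0}^K\Theta_i\Big\|_2\ll\eta+o(1).
\end{equation}

\noindent\emph{Step 1.} We claim that
\begin{equation}\label{unif}
\lim_{K\to\infty}\limsup_{J\to\infty}\limsup_{Z\to\infty}\E\,\E_{m\sim M}U(\varphi_{m,0})=0.
\end{equation}
Choose $m\sim M$, $t_0\leq Y$, $b\in[0,m)$ and $h\in[1,m]^s$ uniformly. Write $b+\omega\cdot h=b_\omega+mj_\omega$ with $0\leq b_\omega<m$, so that $0\leq j_\omega\leq s$. Put $y_\omega=y_m(t_0+b_\omega)$. The signs and the indicators of $\mathcal B_0$ are constant when a cube inside $I$ is moved by multiples of $m$. Therefore the expectation in (\ref{unif}) is
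\begin{equation}\label{cube}
\ll\E\Big(1\big[\min_{1\leq i\leq K}d_J(y_0,z_i)\geq\eta^2\big]\max_{J_1\leq J}\frac1J\Big|\sum_{0\leq j<J_1}\prod_\omega f(y_\omega u^{j+j_\omega})\Big|\Big)+\frac1J+o(1).
\end{equation}
The law of $((y_\omega),(j_\omega),(z_i)_{i\geq1})$ does not involve $J,K$ or $\eta$. Pass to a subsequence along which it converges. In the limit all the points have law $\mu$. The limit is invariant under the diagonal action of $u$, as we see by replacing $t_0$ with $t_0+m$.

For $\omega\neq0$, the residues $b_\omega,b,b_1,b_2,\dots$ are independent and uniform. So Lemma \ref{isolated} applies with $y=y_\omega$ and $z_0=y_0$. Consider an ergodic component on which $d_\infty(y_0,z_i)\geq\eta^2$ for all $i\geq1$. On almost every such component, $y_0$ is independent of each other $y_\omega$. By Lemma \ref{join} it is independent of them jointly, and the product in (\ref{cube}) has mean zero. Letting $J\to\infty$ and then $K\to\infty$, we obtain (\ref{unif}) from the ergodic theorem.

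\medskip
\noindent\emph{Step 2.} Expand $\|\Theta_0\|_2^2$ as the average of $\E_{t\leq Y}\varphi_{m,0}(t)\varphi_{m',0}(t)$. Replace $t$ by $t+m'j$ and average over $j\leq S$. Outside a proportion $O(S/J)+o(1)$ of the $t$, the sequence $\varphi_{m',0}(t+m'j)$ is zero or of the form $\pm f(yu^j)$. Lemma \ref{chowla} gives
$$\|\Theta_0\|_2^2\leq\eta^2+C\,\E_{m\sim M}U(\varphi_{m,0})+O(S/J)+o(1),$$
where $S,C$ depend only on $\eta$. By (\ref{unif}) we can fix $K$ so that $\limsup\E\|\Theta_0\|_2^2\leq2\eta^2$ for all large $J$.

\medskip
\noindent\emph{Step 3.} Let $1\leq i\leq K$. On $I$ write $\varphi_{m,i}=c_0(b)A(j)$, where $A(j)=f(z_iu^j)$ and $c_0$ is extended with period $m$. Outside a proportion $O(q\rho)$ of $I$ we have
$$\varphi_{m,i}-\varphi_{m,i}^\flat=c(b)A(j),\qquad c=c_0-c_0^\flat.$$
The normalized Fourier coefficients on $\Z/m\Z$ satisfy
\begin{equation}\label{fourier}
|\hat c(a)|\ll|\hat c_0(a)|\min\{1,\rho M\|qa/m\|\}.
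\end{equation}

Split $(M,2M]$ into intervals of length $\tau M$. By convexity it is enough to estimate inner products for $m,m'$ in one such interval. Let $c',A'$ belong to $m'$, and let $c''$ be the function on $\Z/m\Z$ which agrees with $c'$ on $[0,m)$. Outside a proportion $O(J\tau)$ of the $b$, the point $t_0+b+mj$ has coordinates $(b+j(m-m'),j)$ with respect to $m'$. The normalized inner product on $I$ is thus
$$\sum_{a\bmod m}\overline{\hat c(a)}\,\widehat{c''}(a)\,\frac m{|I|}\sum_{0\leq j<\lfloor|I|/m\rfloor}A(j)A'(j)e^{-2\pi ijam'/m}+O(J\tau+1/J).$$
By Parseval's identity, the terms with $\|am'/m\|\geq\beta$ contribute $O(\Delta_J(z_i,z_i'))$. Take $q,C_1$ from part 3 of Theorem \ref{primes}. On average over $m'$, the other terms contribute
$$\ll\Big(\sum_a|\hat c(a)|^2\,\mathbb P_{m'}(\|am'/m\|<\beta)\Big)^{1/2}\ll\sqrt\beta+C_1\rho,$$
where (\ref{fourier}) is used for the $a$ with $\|qa/m\|\leq C_1/M$. The laws of $z_i$ and $z_i'$ tend to $\mu$. Hence
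$$\limsup\E\|\Theta_i-\Theta_i^\flat\|_2^2\ll\sqrt\beta+\sup_\lambda\int\Delta_J\,d\lambda+\frac1J+J\tau+(C_1+q)\rho.$$
Choose $\beta$, then $J$ by Lemma \ref{ww}, then $\tau$ (which determines $q$ and $C_1$), and finally $\rho$, so that this is at most $(\eta/K)^2$. Together with (\ref{split}) and Step 2, this proves the proposition.
\end{proof}

\section{Calculations}
\begin{proof}[Proof of Theorem \ref{bilinear}]
Suppose that the theorem fails along a sequence. By convexity we may assume that $a_p\in\{0,1\}$ and that the mean square is at least some $\delta>0$. Fix $\tau$ small compared with $\delta$. By convexity again, the same lower bound holds with the average taken over the primes of some interval $(M_1,M_1+\tau M]\subset(M,2M]$.

Expand the square, and distribute the primes with $a_p=1$ at random between two sets. The diagonal is negligible. We obtain disjoint sets $\cP,\cM$ in this interval, each of size $\gg_\delta M/\log M$, with
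$$\E_{p\in\cP}\,\E_{m\in\cM}\,\E_{n\leq Z}\,\nu(n)F(pn)F(mn)\geq\delta/5.$$
Put $Y=ZM_1^2$ and $\sigma=\sum_{p\in\cP}1/p$. For $\cP'\subset\cP$ define
$$B_{\cP'}(t)=\frac{\nu(t)}\sigma\sum_{p\in\cP',\ p|t}\bar F(t/p).$$
The substitution $t=pmn$ gives
\begin{equation}\label{start}
\E_{m\in\cM}\,\E_{t\leq Y}\,m1_{m|t}F(t/m)B_\cP(t)\geq\delta/5-O(\tau)-o(1)\geq\delta/6.
\end{equation}
From now on constants may depend on $\delta$.

\medskip
\noindent\emph{Step 1. Dropping the condition $m\mid t$.} Choose one point of $\mathcal G$ in each cell of Lemma \ref{cells} (with $S=T$) that meets $\mathcal G$. Call the resulting set $\mathcal Z$, so that $|\mathcal Z|\leq T^D$. Define
$$\Sigma_{m,s}(y;\cP')=\E_{j\leq T}\,f(yu^j)B_{\cP'}(s+mj).$$
Let $n_{m,s}$ count the pairs $(j,p)$ with $j\leq T$, $p\in\cP$, $p\mid s+mj$ and $\nu(s+mj)\neq0$. No prime occurs in two such pairs, because $p\neq m$ and $p>T$. Put
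$$K_0=T\sigma\phi(W_w)/W_w\asymp(\log\log Z)^2.$$
Then $\Sigma_{m,s}(y;\cP)$ is a sum of $n_{m,s}$ terms of size at most $1/K_0$. For $h\geq1$ the mean of $\nu(t)\nu(t+mh)$ over a period is at most $h/\phi(h)$, which is bounded on average. It follows that
\begin{equation}\label{second}
\E_{s\leq Y}(1+m1_{m|s})\,n_{m,s}^2\ll K_0^2.
\end{equation}

In (\ref{start}) write $t=s+mj$ and average over $j\leq T$. By (\ref{second}) we may discard the $s$ with $xu^{s/m}\notin\mathcal G$. So $\max_{y\in\mathcal Z}|\Sigma_{m,s}(y;\cP)|$ has mean $\gg1$ over $m\in\cM$ and multiples $s$ of $m$. By (\ref{second}), the same is true of
$$\Phi_m(s)=\min\Big\{1,\max_{y\in\mathcal Z}|\Sigma_{m,s}(y;\cP)|\Big\}.$$
This is a function of $s\bmod W_w$ and $\operatorname{conf}(s;\{m,\dots,Tm\},\cP)$. Lemma \ref{conf} yields
\begin{equation}\label{all}
\E_{m\in\cM}\,\E_{s\leq Y}\max_{y\in\mathcal Z}|\Sigma_{m,s}(y;\cP)|\gg1.
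\end{equation}

\medskip
\noindent\emph{Step 2. Construction of admissible functions.} Split $\cP$ at random into $\cP_1$ and $\cP_2$. The first part will be used to select orbit segments and the second to test them. Let
$$\Delta_{m,s}=\max_{y\in\mathcal Z}|\Sigma_{m,s}(y;\cP_1)-\Sigma_{m,s}(y;\cP_2)|.$$
By Hoeffding's inequality, its expectation over the splitting is $O(\sqrt{n_{m,s}\log T}/K_0)$. The mean of this over $s$ is $o(1)$, since $\log T\ll\log\log Z$.

Let $(\chi_{m,s},y_{m,s})\in\{\pm1\}\times\mathcal Z$ maximize $\chi\Sigma_{m,s}(y;\cP_1)$, with ties broken by a fixed order. Then
$$\chi_{m,s}\Sigma_{m,s}(y_{m,s};\cP_2)\geq\frac12\max_{y\in\mathcal Z}|\Sigma_{m,s}(y;\cP)|-2\Delta_{m,s}.$$
By (\ref{all}) we can fix the splitting and a class $j_0\bmod T$ so that the left side has mean $\gg1$ over $m\in\cM$ and the $s\leq Y$ with $\lfloor s/m\rfloor\equiv j_0\pmod T$. For all integers $s$ satisfying this congruence put
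$$\varphi_m(s+mj)=\chi_{m,s}f(y_{m,s}u^j)\qquad(1\leq j\leq T),$$
and put $\varphi_m=0$ for $m\notin\cM$. These functions are admissible, and $\Theta=\E_{m\sim M}\varphi_m$ satisfies
\begin{equation}\label{corr}
\E_{t\leq Y}B_{\cP_2}(t)\Theta(t)\geq\delta_1
\end{equation}
for some constant $\delta_1>0$.

\medskip
\noindent\emph{Step 3. The contradiction.} Fix $q$ and $\rho<1/q$, and let $g=\Theta-\Theta^\flat$. By Proposition \ref{slow}, $\E_{t\leq Y}B_{\cP_2}(t)\Theta^\flat(t)=o(1)$. So (\ref{corr}) and the Cauchy--Schwarz inequality give
$$\delta_1^2\leq\frac1\sigma\sum_{p\in\cP_2}\E_{t\leq Y}1_{p|t}\,\nu(t)g(t)^2+o(1).$$
Expand $g^2$ into products $\varphi_m(t+l)\varphi_{m'}(t+l')$, with $0\leq l,l'\leq M$. Each product, multiplied by $\nu(t)$, is a function of $t\bmod W_wmm'T$ and of $\operatorname{conf}(t;A,\cP_1)$, where
$$A=\{l+mj,\ l'+m'j:|j|\leq T\}.$$
Since $\cP_2$ is disjoint from $\cP_1$ and $e^{-R}\log w=o(1)$, Lemma \ref{conf} allows us to replace $1_{p|t}$ by $1/p$. Then Lemma \ref{grid}, with $\eta=\delta_1^2/2$, gives
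$$\delta_1^2\leq\E_{t\leq Y}\,\nu(t)g(t)^2+o(1)\leq C_\eta\|\Theta-\Theta^\flat\|_2^2+\delta_1^2/2+o(1).$$
The constant $C_\eta$ does not depend on $q$ or $\rho$. This contradicts Proposition \ref{rigid}.
\end{proof}

\section{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Since $\mu$ is a probability measure, it is enough to treat $f$ as in Theorem \ref{bilinear}. Fix a small $\epsilon>0$ and put $\mathcal L=\log\log N$. Let $\cP^*$ be the set of primes between $\exp((\log N)^{2\epsilon})$ and $\exp((\log N)^{1-2\epsilon})$. Their reciprocals sum to $(1-4\epsilon+o(1))\mathcal L$.

In this proof $q$ denotes a prime. The variable $r$ runs, with multiplicity, over the ordered products of $k-2$ primes of $\cP^*$; thus $r=1$ if $k=2$. Landau's theorem states that
$$(k-1)!\,|E_k(N)|=(1+o(1))\frac{N\mathcal L^{k-1}}{\log N}.$$
The number of triples $(p,r,q)$ with $p\in\cP^*$ and $prq\leq N$ is $1-O(\epsilon)+o(1)$ times this quantity. In almost all of them the primes are distinct and $q>\sqrt N$, and then the product is counted $(k-1)!$ times. Hence it suffices to show that
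\begin{equation}\label{goal}
\sum_{p\in\cP^*}\sum_{rq\leq N/p}F(prq)\ll(\epsilon+o(1))\frac{N\mathcal L^{k-1}}{\log N},
\end{equation}
with a constant independent of $\epsilon$.

Split the range of $p$ into intervals $(M,(1+\epsilon)M]$. On each of them replace $N/p$ by $Z=N/M$. The total error is acceptable in (\ref{goal}), and (\ref{range}) holds for large $N$. Let $a_p$ be the indicator of the primes of $\cP^*$ in the interval, and put
$$g(n)=|\E_{p\sim M}a_pF(pn)|^2,\qquad A(d)=\E_{n\leq Z/d}\,\nu(n)g(dn).$$

Let $w_1=(\log Z)^{4k+20}$, and take $\theta$ from Lemma \ref{typeI}. The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides upper bound weights $\beta_d$ for the primes in $(w_1,Z^{\theta/10}]$. They are supported on products $d\leq Z^{\theta/2}$ of such primes, and satisfy
$$|\beta_d|\leq1,\qquad\beta_1=1,\qquad\sum_{d|n}\beta_d\geq0,\qquad0\leq\sum_d\frac{\beta_d}d\ll\frac{\log w_1}{\log Z}.$$
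For large $N$, every $r$ is at most $Z^{\theta/2}$ and prime to $W_{w_1}$. Since $g\geq0$,
$$\sum_{rq\leq Z}g(rq)\leq\frac{\phi(W_w)}{W_w}\,Z\sum_{r,d}\frac{\beta_d}{rd}A(rd)+O(Z^{1/2}).$$
An integer has $O((\log Z)^{k-2})$ representations as $rd$. Expanding $g$ and using Lemma \ref{typeI}, we may replace $A(rd)$ by $A(1)$ with an error $O(Z(\log Z)^{-4})$. Since $\log w_1\ll\log w$, and $A(1)=o(1)$ by Theorem \ref{bilinear}, we obtain
$$\sum_{rq\leq Z}g(rq)=o\Big(\frac{Z\mathcal L^{k-2}}{\log Z}\Big),$$
uniformly in $M$. There are $O(Z\mathcal L^{k-2}/\log Z)$ pairs $(r,q)$. By the Cauchy--Schwarz inequality, the interval contributes $o(N\mathcal L^{k-2}/(\log N\log M))$ to (\ref{goal}). The sum of $1/\log M$ over the intervals is $O(\mathcal L/\epsilon)$. This proves (\ref{goal}), and the theorem follows on letting $\epsilon\to0$.
\end{proof}

\section{Further Discussions}
The main theorem also covers an orbit whose closure is a finite-volume orbit of a simple subgroup with finite center, since we may replace $G$ by that subgroup. For general orbit closures Lemma \ref{join} can fail, and we make no claim about them.

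The proof gives no rate of convergence, because Theorems \ref{ratner} and \ref{dm} are used qualitatively. It also leaves open the case $k=1$, which contains the conjecture of Margulis. Our bilinear estimate needs one factor of size $Z^{o(1)}$. Almost every product of $k\geq2$ primes has such a factor, while the known methods for detecting primes require bilinear estimates in ranges that are fixed powers of $Z$.

\end{document}
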